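\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Kill}{Kill}
\numberwithin{equation}{section}

\begin{document}

\title{Sharp inequalities for Radon transforms on symmetric $R$-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Radon transform from the $j$-dimensional to the $k$-dimensional subspaces of $\mathbb R^n$, $\mathbb C^n$ or $\mathbb H^n$ is shown to be a contraction from $L^{n/k}$ to $L^{n/j}$, and the cases of equality are determined. In the real case, this proves a conjecture of B. Rubin. A parallel result is obtained on every simple symmetric $R$-space which is not of tube type. Boundedness comes from the meromorphic continuation of the intertwining operators for the generalized principal series. The exact norm comes from a second variation along the noncompact group.
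\end{abstract}
\footnotetext[0]{2020 Mathematics Subject Classification : 44A12, 43A85, 22E46, 52A40}

\section*{Introduction}

Let $\mathbb F$ be $\mathbb R$, $\mathbb C$ or $\mathbb H$, and let $Gr_j$ be the Grassmannian of $j$-dimensional subspaces of $\mathbb F^n$, with its invariant probability measure. For $0<j<k<n$, the \emph{Radon transform} $R_{j,k}f$ of a function $f$ on $Gr_j$ is the function on $Gr_k$ whose value at $E$ is the mean of $f$ over the subspaces of $E$. The definition involves only the compact group, but $R_{j,k}$ is covariant under $SL_n(\mathbb F)$, and this singles out one pair of Lebesgue exponents. For $\mathbb F=\mathbb R$, B. Rubin \cite{r2} conjectured the corresponding sharp inequality
\[
\Big(\int_{Gr_k}|R_{j,k}f|^{n/j}\,dE\Big)^{j/n}\leq\Big(\int_{Gr_j}|f|^{n/k}\,dF\Big)^{k/n}\ ,\tag{$*$}
\]
together with its equivalent form for the $j$-plane to $k$-plane transform.

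The case $j=1$ has a long history. In convex geometry it is the intersection inequality of Busemann \cite{bu} and its extension by Busemann--Straus \cite{bs} and Grinberg \cite{gri} (see \cite{ga}, \cite{dpp} for sets and functions). In analysis it is the endpoint estimate for the $k$-plane transform (\cite{os}, \cite{dru}, \cite{ch1}). Its best constant, conjectured in \cite{bl}, was found by Christ \cite{ch2} and Drouot \cite{dro}, and Flock \cite{fl} completed the description of the extremal functions. The case $k=n-1$ follows by duality. These sharp results rest on symmetrization in $\mathbb R^n$. General criteria for the boundedness of Radon-like operators are available \cite{gre}, but they do not give best constants. As far as I know, $(*)$ has remained open for $1<j<k<n-1$.

Here $(*)$ is proved for all $j,k,n$ and for the three fields. The natural framework is that of \emph{symmetric $R$-spaces}, and the same proof gives a sharp inequality on each simple symmetric $R$-space of non-tube type.

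The starting point is the work of J.-L. Clerc \cite{c}. On any symmetric $R$-space, he writes the intertwining operators $J_\lambda$ as integrals against the powers of a covariant kernel, and he continues them in $\lambda$ by a Bernstein--Sato identity. In the non-tube case, we show that a Radon transform sits at one of the poles, between a line where the normalized operator is unitary and a line where its kernel is bounded. Interpolation then gives the inequality with some constant, as in \cite{os} and \cite{str}. An induction on the codimension extends this to all pairs of Grassmannians.

To see that the constant is $1$, we maximize for subcritical exponents and move the maximizer by the noncompact group. The first variation says that a centre of mass vanishes. The second variation then has trace zero, so it is degenerate, and this forces the maximizer to be constant. The joint use of centre of mass and second variation is due to Frank and Lieb \cite{frl}, and its subcritical form is found in \cite{hw}. Their arguments end with an inequality between eigenvalues, which is replaced here by an identity.

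The real projective space may serve as a guide. The kernel is $|\langle x,y\rangle|^s$. It is bounded for $\Re s=0$, it gives unitary operators for $\Re s=-n/2$, and its residue at $s=-1$ is the Funk transform. The degeneracy of the second variation means that every hyperplane section of a maximizer is isotropic, a property known to characterize the constants among even functions \cite{mrs}.

Section 1 states the results, and Section 2 collects three facts on the Jacobians of the action. Section 3 locates the Radon transform in the family $J_\lambda$. Boundedness is proved in Section 4 for the spaces of non-tube type and in Section 5 for Grassmannians. Section 6 contains the variational argument, Section 7 finishes the proof, and Section 8 gives three consequences. M\"ollers, \'Olafsson and {\O}rsted \cite{moo} asked for sharp Hardy--Littlewood--Sobolev inequalities on symmetric $R$-spaces. Theorem \ref{main2} is such an inequality for one singular value of $\lambda$, and the other values are not treated here.

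\section{Radon pairs and the main results}

Let $G$ be a connected real Lie group with finite centre and simple Lie algebra $\mathfrak g$. Let $\sigma$ be a Cartan involution, $K=G^\sigma$, and $\mathfrak g=\mathfrak k\oplus\mathfrak q$ the Cartan decomposition. We use the inner product $\langle A,A'\rangle=-\Kill(A,\sigma A')$.

Let $H\in\mathfrak q$ be such that $\ad H$ has eigenvalues $-1,0,1$, with eigenspaces $\mathfrak n_-,\mathfrak h,\mathfrak n_+$. Let $P$ be the normalizer of $\mathfrak p=\mathfrak h\oplus\mathfrak n_+$. Then $X=G/P$ is a \emph{symmetric $R$-space} of $G$. It is a compact connected symmetric space $K/K^o$, where the stabilizer $K^o$ of the origin $o$ is the centralizer of $H$ in $K$.

Every homogeneous space of $K$ is given its invariant probability measure. When $G$ acts on it, $\omega(g,x)$ denotes the Jacobian of $g$ at $x$.

A \emph{Radon pair} consists of two symmetric $R$-spaces $X_1,X_2$ of $G$ and a $K$-orbit $Z\subset X_1\times X_2$ which is stable under $G$, such that
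\begin{equation}\label{jac}
\omega_Z\big(g,(x_1,x_2)\big)=\omega_1(g,x_1)^{\nu_1}\,\omega_2(g,x_2)^{\nu_2}
\end{equation}
for some constants with $0<\nu_1,\nu_2<1$ and $\nu_1+\nu_2>1$. Its \emph{Radon transform} $R$ averages over the fibres of $Z\to X_2$, so that
\[
B(f,h):=\int_Zf(x_1)h(x_2)\,dz=\int_{X_2}(Rf)\,h\,dx_2\ .
\]
By a change of variable, \eqref{jac} gives the \emph{covariance property}
\begin{equation}\label{cov}
R\big(\omega_1(g,\cdot)^{\nu_1}\,f\circ g\big)=\omega_2(g,\cdot)^{1-\nu_2}\,(Rf)\circ g\ .
\end{equation}
The norms of $f$ in $L^{1/\nu_1}$ and of $Rf$ in $L^{1/(1-\nu_2)}$ are unchanged by these transformations. Three questions arise :

$\bullet$ is $R$ bounded from $L^{1/\nu_1}(X_1)$ to $L^{1/(1-\nu_2)}(X_2)$ ?

$\bullet$ what is its norm ?

$\bullet$ which functions are extremal ?

\medskip

They will be answered for two families. For the first, let $G=SL_n(\mathbb F)$, $X_1=Gr_j$, $X_2=Gr_k$ and $Z=\{(F,E),\ F\subset E\}$. For a linear isomorphism $g$ between Hermitian spaces of dimension $n$, let $|g|_F$ be the factor by which $g$ multiplies the Euclidean volume in the subspace $F$, and let $|g|$ be the same factor for the whole space. The tangent space of $Gr_j$ at $F$ is $\Hom_{\mathbb F}(F,\mathbb F^n/F)$, whence
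\begin{equation}\label{jacgr}
\omega(g,F)=|g|^j\,|g|_F^{-n}\ .
\end{equation}
Apply this to the base $Gr_k$ and to the fibres $Gr_j(E)$ of $Z$. For $g\in G$, one gets $\omega_Z=|g|_E^{j-n}|g|_F^{-k}$. So this is a Radon pair, with $\nu_1=k/n$ and $\nu_2=(n-j)/n$.

\begin{theorem}\label{main1}
Let $\mathbb F=\mathbb R,\mathbb C$ or $\mathbb H$ and $0<j<k<n$. For every $f\in L^{n/k}(Gr_j)$,
\[
\|R_{j,k}f\|_{n/j}\leq\|f\|_{n/k}\ .
\]
Equality holds if and only if $f(F)=C\,|g|_F^{-k}$ almost everywhere, for some $C\in\mathbb C$ and $g\in SL_n(\mathbb F)$.
\end{theorem}

For the second family we use the notation of \cite{c}, Section 2. Let $X$ be a simple symmetric $R$-space of rank $r$, with characteristic numbers $a,b,c$ and genus $p=(r-1)a+b+2c$. Assume that $X$ is \emph{not of tube type}, that is $b>0$. Let $a_\theta$, $\theta\in(\mathbb R/\pi\mathbb Z)^r$, be the points of the standard maximal torus, and put $\theta^*=(\frac\pi2,\dots,\frac\pi2)$. Define
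\[
R_Xf(\kappa o)=\int_{K^o}f(\kappa\kappa'a_{\theta^*})\,d\kappa'\quad(\kappa\in K),\qquad\lambda_0=\frac b{2p}\ ,\qquad\nu=\frac12+\lambda_0\ .
\]

\begin{theorem}\label{main2}
For every $f\in L^{1/\nu}(X)$,
\[
\|R_Xf\|_{1/(1-\nu)}\leq\|f\|_{1/\nu}\ .
\]
Equality holds if and only if $f=C\,\omega(g,\cdot)^\nu$ almost everywhere, for some $C\in\mathbb C$ and $g\in G$.
\end{theorem}

Besides Grassmannians, this covers the groups $SO(2r+1)$, their complex analogues $SO(4r+2)/U(2r+1)$, the octonionic projective plane, and the $R$-spaces of the split and complex groups of type $E_6$. For instance, on $SO(n)$ with $n$ odd, convolution with the invariant probability measure on the negatives of the reflections is a contraction from $L^{(2n-2)/n}$ to $L^{(2n-2)/(n-2)}$.

We shall often use \emph{smoothing operators} $Af(x)=\int_Kf(\kappa^{-1}x)\psi(\kappa)\,d\kappa$, where $\psi$ is a nonnegative $K$-finite function of integral $1$. They have finite rank, their range consists of $K$-finite functions, and they are contractions on every $L^q$. By the Peter--Weyl theorem, some sequence $A_N$ of them tends strongly to the identity on each $L^q$, $q<\infty$.

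\section{Jacobians and divergences}

An element $Y\in\mathfrak g$ acts on functions by $Yf(x)=\frac d{dt}f(\exp(tY)x)\big|_{t=0}$. The divergence of this vector field is
\[
\xi_Y(x)=\frac d{dt}\,\omega(\exp tY,x)\Big|_{t=0}\ .
\]
It is linear in $Y$, vanishes for $Y\in\mathfrak k$, and satisfies $\xi_{\Ad(\kappa)Y}(\kappa x)=\xi_Y(x)$ for $\kappa\in K$. For a Radon pair, write $\xi^1,\xi^2,\xi^Z$ for the divergences on $X_1,X_2,Z$. By \eqref{jac},
\begin{equation}\label{xi}
\xi_Y^Z=\nu_1\xi_Y^1+\nu_2\xi_Y^2\ .
\end{equation}
Fix orthonormal bases $(Y_\ell)$ of $\mathfrak q$ and $(W_i)$ of $\mathfrak k$, and let $L=-\sum_iW_i^2$.

\begin{lemma}\label{harm}
On each of $X_1,X_2,Z$, and at every point $x$,
\[
\sum_\ell\frac{d^2}{dt^2}\,\omega(\exp tY_\ell,x)\Big|_{t=0}=0\ .
\]
\end{lemma}

\begin{proof}
The sum is the trace of the Hessian at $0$ of $Y\mapsto\omega(\exp Y,x)$ on $\mathfrak q$. Since $\omega(\kappa g\kappa^{-1},\kappa x)=\omega(g,x)$, it is a $K$-invariant function of $x$, hence a constant. Its integral is zero, because $\int\omega(g,x)\,dx=1$ for all $g$.
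\end{proof}

The next formula is the spectrum generating relation of \cite{boo}.

\begin{lemma}\label{comm}
On a symmetric $R$-space, the functions $\xi_Y$, $Y\in\mathfrak q$, separate the points, and as operators on smooth functions
\begin{equation}\label{sg}
Y+\tfrac12\xi_Y=L\xi_Y-\xi_YL\qquad(Y\in\mathfrak q)\ .
\end{equation}
\end{lemma}

\begin{proof}
For $Y\in\mathfrak p$, the number $\xi_Y(o)$ is the trace of $\ad Y$ on $\mathfrak g/\mathfrak p$, which is $-\frac12\Kill(H,Y)$. Both expressions vanish on $\mathfrak k$, and $\mathfrak g=\mathfrak k+\mathfrak p$. Hence
\[
\xi_Y(\kappa o)=-\tfrac12\Kill\big(\Ad(\kappa)H,Y\big)
\]
for all $Y$. This gives the first statement.

Let $Y\in\mathfrak q$. For $W\in\mathfrak k$ the last formula gives $(W\xi_Y)(o)=\frac12\langle W,[H,Y]\rangle$. So the vector field $\sum_i(W_i\xi_Y)W_i$ has the same value at $o$ as $\frac12[H,Y]$. As $\ad H=-1$ on $\mathfrak g/\mathfrak p$, this is the value of $-\frac12Y$. By $K$-equivariance, $\sum_i(W_i\xi_Y)W_i=-\frac12Y$ everywhere. Taking divergences gives $L(\xi_Y)=\frac12\xi_Y$, and \eqref{sg} follows from the Leibniz rule.
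\end{proof}

A probability measure $\pi$ on $Z$ is said to be \emph{centred} if $\int\xi^Z_Y\,d\pi=0$ for all $Y\in\mathfrak q$. The following barycentre lemma is needed only for the cases of equality.

\begin{lemma}\label{centre}
If $\pi$ is absolutely continuous, then $g_*\pi$ is centred for some $g\in G$.
\end{lemma}

\begin{proof}
Let $\Theta(g)=-\int\log\omega_Z(g,z)\,d\pi(z)$. By the chain rule, $g_*\pi$ is centred when $g$ is a critical point of $\Theta$. As $\Theta$ is left $K$-invariant and $G=K\exp\mathfrak q$, it suffices to show that $\Theta\circ\exp$ has a minimum on $\mathfrak q$.

Let $X$ be $X_1$ or $X_2$, of dimension $N$. The Killing form identifies the cotangent space at $x$ with the nilradical $\mathfrak n_x$ of the isotropy algebra. Hence $\omega(g,x)^{-1}=\|gv_x\|$, where $v_x$ is a unit vector of $\Lambda^N\mathfrak n_x\subset\Lambda^N\mathfrak g$. The $v_x$ span a nontrivial $G$-module. A nonzero $Y\in\mathfrak q$ acts on it by a nonzero symmetric operator of trace zero, whose largest eigenvalue $\epsilon$ is therefore positive.

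The function $t\mapsto\log\|\exp(tY)v_x\|$ is convex, and is $O(|t|)$ uniformly in $x$. It is equivalent to $\epsilon t$ as $t\to+\infty$, unless $v_x$ is orthogonal to the eigenspace of $\epsilon$. The exceptional $x$ form a proper analytic subset, which has measure zero. By \eqref{jac} and dominated convergence, $t\mapsto\Theta(\exp tY)$ is convex, vanishes at $0$ and tends to $+\infty$. By compactness of the unit sphere of $\mathfrak q$, $\Theta\circ\exp$ is positive outside a ball, so it has a minimum.
\end{proof}

\section{The Radon transform in the family of intertwining operators}

In this section and the next, $X$ is a simple symmetric $R$-space with $b>0$. Put $u_i=\cos^2\theta_i$, and for $\lambda\in\mathbb C$ let
\[
\rho_\lambda(g)f(x)=\omega(g^{-1},x)^{\frac12+\lambda}f(g^{-1}x)\ .
\]
The following results are taken from \cite{c}.

\medskip

$i)$ (Sections 1 and 6) There is a continuous $K$-invariant kernel $\widetilde c$ on $X\times X$ with $\widetilde c(o,a_\theta)=(u_1\cdots u_r)^{p/2}$. For $\Re\lambda\geq\frac12$, the operator $J_\lambda$ with kernel $\widetilde c^{\,\lambda-\frac12}$ satisfies
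\begin{equation}\label{intw}
J_\lambda\,\rho_\lambda(g)=\rho_{-\lambda}(\sigma g)\,J_\lambda\ .
\end{equation}

$ii)$ (Sections 2, 3 and 7) The Weyl group of $X$ consists of all signed permutations. On $K^o$-invariant functions, the measure $\widetilde c(o,x)^{\lambda-\frac12}dx$ is a fixed multiple of $w_\alpha(u)\,du$ on $[0,1]^r$, where
\[
w_\alpha=\prod_iu_i^{\alpha-1}(1-u_i)^{\beta-1}\prod_{i<l}|u_i-u_l|^{2\gamma},
\]
\[
\alpha=\frac c2+\frac p2\Big(\lambda-\frac12\Big),\qquad\beta=\frac{b+c}2,\qquad\gamma=\frac a4\ .
\]
In particular, by Selberg's formula,
\begin{equation}\label{selberg}
S(\lambda):=J_\lambda1=C\prod_{i=0}^{r-1}\frac{\Gamma(\alpha+i\gamma)}{\Gamma(\alpha+\beta+(r-1+i)\gamma)}\ .
\end{equation}

$iii)$ (Sections 9--13) In the noncompact picture, the kernel is a power of a nonnegative polynomial $\mathbf k(x,y)$, which satisfies a Bernstein--Sato identity $B_s(x,\partial_x)\mathbf k^s=\mathbf b(s)\mathbf k^{s-1}$. As a consequence, $J_\lambda$ extends meromorphically to $\mathbb C$ as a family of convolution operators with distribution kernels. The relation \eqref{intw} persists.

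\medskip

Let $T_\lambda=S(\lambda)^{-1}J_\lambda$. The space $L^2(X)$ is a multiplicity-free sum of $K$-types $V_\mu$, and $T_\lambda$ acts on $V_\mu$ by a scalar $\eta_\mu(\lambda)$. Note that
\begin{equation}\label{shift}
\alpha+(r-1)\gamma=\frac p2(\lambda-\lambda_0)\ ,\qquad\alpha+\beta+(r-1)\gamma=\frac p2\lambda+\frac{b+2c}4\ .
\end{equation}
So $\lambda_0$ is a pole of $S$, hence of $J_\lambda$.

\begin{proposition}\label{value}
The functions $\eta_\mu$ are rational. The family $T_\lambda$ has no pole in $\Re\lambda\geq0$, and $T_{\lambda_0}=R_X$.
\end{proposition}

For real Grassmannians, the last identity is known (see \cite{r1}). To prove it in general, we repeat the integration by parts behind $iii)$ in the radial variables, in the manner of Aomoto \cite{ao}.

\begin{proof}
The spherical function of $V_\mu$ restricts to the torus as a trigonometric polynomial invariant under the Weyl group. So it is a symmetric polynomial $Q_\mu(u)$. For $\Re\alpha>0$ we have $\eta_\mu(\lambda)=\mathcal E_\alpha(Q_\mu)$, where $\mathcal E_\alpha(Q)=\int Qw_\alpha\,du\big/\int w_\alpha\,du$. Let
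\begin{align*}
D_\alpha Q&=w_\alpha^{-1}\sum_i\partial_i\big(u_i(1-u_i)w_\alpha\,\partial_iQ\big)\\
&=\sum_i\Big(u_i(1-u_i)\partial_i^2+\big(\alpha-(\alpha+\beta)u_i\big)\partial_i+2\gamma\sum_{l\neq i}\frac{u_i(1-u_i)}{u_i-u_l}\,\partial_i\Big)Q\ .
\end{align*}
This operator preserves symmetric polynomials, and the first expression shows that
\begin{equation}\label{char}
\mathcal E_\alpha(1)=1,\qquad\mathcal E_\alpha\circ D_\alpha=0\ .
\end{equation}

Order the monomial symmetric polynomials $M_{\mathbf m}$, $m_1\geq\dots\geq m_r\geq0$, first by degree and then lexicographically. Then $D_\alpha M_{\mathbf m}$ equals $-d_{\mathbf m}M_{\mathbf m}$ plus a combination of earlier terms with coefficients affine in $\alpha$, where
\[
d_{\mathbf m}=\sum_im_i(m_i-1)+\big(\alpha+\beta+(r-1)\gamma\big)\sum_im_i+\gamma\sum_i(r+1-2i)m_i\ .
\]
The last sum is nonnegative because the $m_i$ decrease. By \eqref{shift}, $\Re d_{\mathbf m}>0$ whenever $\Re\lambda\geq0$ and $\mathbf m\neq0$. Hence, on this half-plane, the conditions \eqref{char} determine a unique linear form by recursion, and its values are rational functions of $\lambda$ with no pole there. Thus the $\eta_\mu$ have no pole in $\Re\lambda\geq0$. Neither has $T_\lambda$, since a polar coefficient would vanish on all $K$-finite functions.

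Finally, $D_\alpha$ lowers degrees by at most one. So $(D_\alpha Q)(0)$ depends only on the linear term $\ell\sum_iu_i$ of $Q$, and it equals $\ell\,r\big(\alpha+(r-1)\gamma\big)$. This vanishes for $\lambda=\lambda_0$. For this value, $Q\mapsto Q(0)$ therefore satisfies \eqref{char}, and $\eta_\mu(\lambda_0)=Q_\mu(0)$. The point $u=0$ is $a_{\theta^*}$, so $Q_\mu(0)$ is the eigenvalue of $R_X$ on $V_\mu$.
\end{proof}

Let $X_1=X$, and let $X_2$ be $X$ with $g$ acting through $\sigma g$. This is the symmetric $R$-space defined by $-H$. Let $Z$ be the $K$-orbit of $(a_{\theta^*},o)$.

\begin{proposition}\label{pair}
The triple $(X_1,X_2,Z)$ is a Radon pair with $\nu_1=\nu_2=\nu$, and its Radon transform is $R_X$.
\end{proposition}

\begin{proof}
By Proposition \ref{value}, the relation \eqref{intw} at $\lambda_0$ says that $R_X$ satisfies \eqref{cov} with $\nu_1=\nu_2=\nu$. Regard $dz$ as a measure on $X_1\times X_2$. Then \eqref{cov} means that $g$ maps $\omega_1(g,\cdot)^\nu\omega_2(g,\cdot)^\nu dz$ to $dz$. Hence the support $Z$ is stable under $G$, and \eqref{jac} holds. Lastly $\frac12<\nu<1$, since $0<b<p$.
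\end{proof}

\section{Boundedness for the spaces of non-tube type}

\begin{lemma}\label{unit}
If $\Re\lambda=0$, then $|\eta_\mu(\lambda)|=1$ for all $\mu$.
\end{lemma}

\begin{proof}
By \eqref{sg}, for $Y\in\mathfrak q$,
\[
d\rho_\lambda(Y)=-[L,\xi_Y]-\lambda\xi_Y,\qquad d\rho_{-\lambda}(\sigma Y)=[L,\xi_Y]-\lambda\xi_Y\ .
\]
Suppose that $\xi_YV_\mu$ is not orthogonal to $V_{\mu'}$. Let $\delta\in\mathbb R$ be the eigenvalue of $L$ on $V_{\mu'}$ minus its eigenvalue on $V_\mu$. Then \eqref{intw} gives
\[
(\lambda+\delta)\,\eta_{\mu'}(\lambda)=(\lambda-\delta)\,\eta_\mu(\lambda)\ .
\]
For imaginary $\lambda\neq0$, it follows that $|\eta_{\mu'}(\lambda)|=|\eta_\mu(\lambda)|$. By Lemma \ref{comm} and the Stone--Weierstrass theorem, a chain of such steps links each $K$-type to the constants, on which $T_\lambda$ is the identity. The case $\lambda=0$ follows by continuity.
\end{proof}

\begin{proposition}\label{bound1}
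The operator $R_X$ is bounded from $L^{1/\nu}$ to $L^{1/(1-\nu)}$, and it is compact on $L^2$.
\end{proposition}

\begin{proof}
Let $A$ be a smoothing operator, and consider $U_\lambda=e^{\lambda^2}AT_\lambda$ on the strip $0\leq\Re\lambda\leq\frac12$. It involves finitely many $\eta_\mu$, so it is a bounded holomorphic family of operators of finite rank.

For $\Re\lambda=0$, its norm on $L^2$ is at most $1$ by Lemma \ref{unit}. For $\Re\lambda=\frac12$, the kernel of $T_\lambda$ has modulus $|S(\lambda)|^{-1}$ almost everywhere. On this line $\Re\alpha=c/2>0$, so by \eqref{selberg} and Stirling's formula, $S$ has no zero and $|S|^{-1}$ grows polynomially. Hence $U_\lambda$ is bounded from $L^1$ to $L^\infty$, uniformly in $A$ and $\Im\lambda$.

Stein's interpolation theorem \cite{st}, applied at $\lambda_0$, bounds $AR_X$ from $L^{1/\nu}$ to $L^{1/(1-\nu)}$ uniformly in $A$. The first statement follows on taking $A=A_N$ and letting $N\to\infty$.

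The sequence $\big(e^{\lambda^2}\eta_\mu(\lambda)\big)_\mu$ is bounded in $\ell^\infty$ for $\Re\lambda=0$. It is bounded in $\ell^2$ for $\Re\lambda=\frac12$, since $T_\lambda$ then has Hilbert--Schmidt norm $|S(\lambda)|^{-1}$. The same theorem, applied to finite sets of indices, gives $\sum_\mu|\eta_\mu(\lambda_0)|^{1/\lambda_0}<\infty$. So the eigenvalues of $R_X$ tend to $0$.
\end{proof}

\section{Boundedness for Grassmannians}

Denote by $\mathcal S(j,k,n)$ the statement that $R_{j,k}$ is bounded from $L^{n/k}$ to $L^{n/j}$ on the Grassmannians of $\mathbb F^n$. Taking adjoints and orthogonal complements shows that
\begin{equation}\label{dual}
\mathcal S(j,k,n)\iff\mathcal S(n-k,n-j,n)\ .
\end{equation}

We first pass to the noncompact picture. Write $n=k+m$ and $\mathbb F^n=\mathbb F^k\oplus\mathbb F^m$. Almost every $E\in Gr_k$ is the graph of a map $M\in\Hom(\mathbb F^k,\mathbb F^m)$. Almost every $F\in Gr_j$ is the graph of a map $y\in\Hom(V,\mathbb F^m)$, with $V\in Gr_j(\mathbb F^k)$. Use the measures $dM$ and $dV\,dy$, where $dM$ and $dy$ are Lebesgue measures, and put
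\[
I_m\varphi(M)=\int_{Gr_j(\mathbb F^k)}\varphi(V,M_{|V})\,dV\ .
\]

\begin{lemma}\label{chart}
$\mathcal S(j,k,n)$ holds if and only if $I_m$ is bounded from $L^{n/k}$ to $L^{n/j}$.
\end{lemma}

\begin{proof}
Let $g_M(x,x')=(x,x'+Mx)$. Put $v_2(M)=|g_M|_{\mathbb F^k}$ and $v_1(V,M_{|V})=|g_M|_V$. The map $g_M$ preserves both measures just introduced, and it sends $(V,0)$ to $(V,M_{|V})$. By \eqref{jacgr} and invariance under the unitary group of $\mathbb F^k$,
\[
dF=C\,v_1^{-n}\,dV\,dy,\qquad dE=C'\,v_2^{-n}\,dM\ .
\]
By \eqref{jacgr} again, the invariant probability measure on $Gr_j(E)$ is $v_2^jv_1^{-k}dV$. Hence $R_{j,k}f=v_2^j\,I_m(v_1^{-k}f)$, and the weights cancel in the two norms.
\end{proof}

\begin{lemma}\label{ind}
If $\mathcal S(j,k,k+1)$ holds, then $\mathcal S(j,k,n)$ holds for all $n>k$.
\end{lemma}

\begin{proof}
Assume $\mathcal S(j,k,n)$, with $n=k+m$. Put
\[
s=\frac{n+1}k,\qquad e=\frac{n+1}n,\qquad\vartheta=\frac{k+1}{n+1}\ .
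\]
For a nonnegative function $\psi(V,t)$, $t\in\Hom(V,\mathbb F)$, let $\Phi(V)=\|\psi(V,\cdot)\|_s^{e}$. We claim that
\begin{equation}\label{mixed}
\|I_1\psi\|_{(n+1)/j}\leq C\Big(\int\Phi\,dV\Big)^{1/e}\ .
\end{equation}
By homogeneity assume $\int\Phi\,dV=1$. Write $\psi=\psi_1^\vartheta\,\Phi^{1-\vartheta}$, with $\psi_1=0$ where $\Phi=0$. H\"older's inequality in $V$ gives $I_1\psi\leq(I_1\psi_1)^\vartheta$. Moreover
\[
\iint\psi_1^{(k+1)/k}\,dt\,dV=\int\Phi^{\frac se-s(1-\vartheta)}\,dV=\int\Phi\,dV=1\ .
\]
So $\|I_1\psi_1\|_{(k+1)/j}\leq C$ by the hypothesis, and this gives \eqref{mixed}.

Now split off the last coordinate of $\mathbb F^{m+1}$, writing $M=(M',M'')$ and $y=(y',t)$. For $\varphi\geq0$, let $\Phi(V,y')=\|\varphi(V,y',\cdot)\|_s^e$. For fixed $M'$, apply \eqref{mixed} to $\psi(V,t)=\varphi(V,M'_{|V},t)$ :
\[
\int\big(I_{m+1}\varphi(M',M'')\big)^{(n+1)/j}\,dM''\leq C\big(I_m\Phi(M')\big)^{n/j}\ .
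\]
Integrate in $M'$ and use $\mathcal S(j,k,n)$. Since $en/k=s$, the result is at most
\[
C\Big(\iint\Phi^{n/k}\,dy'\,dV\Big)^{k/j}=C\,\|\varphi\|_s^{(n+1)/j}\ .
\]
This is $\mathcal S(j,k,n+1)$.
\end{proof}

\begin{proposition}\label{bound2}
For $0<j<k<n$, the operator $R_{j,k}$ is bounded from $L^{n/k}$ to $L^{n/j}$, and it is compact from $L^2$ to $L^2$.
\end{proposition}

\begin{proof}
Let $l\geq2$ and $d=\dim_{\mathbb R}\mathbb F$. The projective space $X$ of $\mathbb F^{l+1}$ has $r=1$, $b=d(l-1)$, $c=d$, so that $\nu=l/(l+1)$. The operator $R_X$ averages over the lines orthogonal to a given line. Hence Proposition \ref{bound1} gives $\mathcal S(1,l,l+1)$, and Lemma \ref{ind} gives $\mathcal S(1,l,n)$ for all $n>l$. Take $l=k+1-j$ and $n=k+1$. By \eqref{dual} we get $\mathcal S(j,k,k+1)$, and a second use of Lemma \ref{ind} proves the first statement.

Fix $F_0\subset E_0$, and let $K_1,K_2$ be the identity components of their stabilizers in $K$. With $R=R_{j,k}$,
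\[
R^*Rf(\kappa F_0)=\int_{K_1}\int_{K_2}f(\kappa\kappa_1\kappa_2F_0)\,d\kappa_2\,d\kappa_1\ .
\]
So $(R^*R)^j$ is the convolution with the image of Haar measure under the analytic map $(K_1\times K_2)^j\to Gr_j$ which multiplies all the entries and applies the product to $F_0$. This map is onto, because any $F$ is reached from $F_0$ by exchanging one basis vector at a time. By Sard's theorem it is a submersion at some point, hence almost everywhere, its source being connected. The image measure is therefore absolutely continuous, and $(R^*R)^j$ is compact. As $R^*R$ is self-adjoint, $R$ is compact.
\end{proof}

\section{The second variation}

In this section $(X_1,X_2,Z)$ is any Radon pair.

\begin{lemma}\label{rigid}
Let $f\in L^1(X_1)$ satisfy
\begin{equation}\label{iso}
\nu_1R(\xi_Y^1f)=(1-\nu_2)\,\xi_Y^2\,Rf\qquad\text{for all }Y\in\mathfrak q\ .
\end{equation}
Then $Rf$ is constant.
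\end{lemma}

\begin{proof}
The solutions of \eqref{iso} form a closed $K$-invariant subspace. Replacing $f$ by $A_Nf$, we may assume that $f$ is $K$-finite, and then $Lf$ is also a solution. Let $\chi=(1-\nu_2)/\nu_1$, so that $\chi<1$.

The operator $R$ commutes with $L$, and the formula $Y=[L,\xi_Y]-\frac12\xi_Y$ holds on both $X_1$ and $X_2$. Applying \eqref{iso} to $f$ and to $Lf$, we get
\[
R(Yf)=\chi\,Y(Rf)\ .
\]
On the other hand, the derivative of \eqref{cov} reads
\[
R(Yf)+\nu_1R(\xi^1_Yf)=Y(Rf)+(1-\nu_2)\,\xi_Y^2\,Rf\ ,
\]
so that $R(Yf)=Y(Rf)$ by \eqref{iso}. Hence $Y(Rf)=0$ for all $Y\in\mathfrak q$. Since $\mathfrak q$ generates $\mathfrak g$, $Rf$ is constant.
\end{proof}

\begin{proposition}\label{max}
Let $0<\tau\leq1$ and $q_i=1/(\tau\nu_i)$. Assume that $B$ is bounded on $L^{q_1}\times L^{q_2}$ with norm $\Lambda$, and that $B(f,h)=\Lambda$ for nonnegative $f,h$ of norm $1$. If $\tau=1$, assume also that the probability measure $d\pi=\Lambda^{-1}fh\,dz$ is centred. Then $f=1$ and $h=1$.
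\end{proposition}

\begin{proof}
The case of equality in H\"older's inequality gives
\begin{equation}\label{el}
Rf=\Lambda h^{q_2-1},\qquad R^*h=\Lambda f^{q_1-1}\ .
\end{equation}
Thus the marginals of $\pi$ are $f^{q_1}dx_1$ and $h^{q_2}dx_2$.

Let $\phi$ be a bounded real measurable function on $X_2$, let $Y\in\mathfrak q$ and $g_t=\exp tY$. Apply the bound for $B$ to $f\circ g_t^{-1}$ and $(e^{s\phi}h)\circ g_t^{-1}$, and change variables. We find that the function
\begin{align*}
\Psi_Y(s,t)=\log\int e^{s\phi}\omega_Z(g_t,\cdot)\,d\pi&-\frac1{q_1}\log\int\omega_1(g_t,\cdot)\,d\pi\\
&-\frac1{q_2}\log\int e^{sq_2\phi}\omega_2(g_t,\cdot)\,d\pi
\end{align*}
is nonpositive. It vanishes at $(0,0)$. It is smooth, and this requires no regularity of $f$ or $h$. All derivatives below are taken at $(0,0)$.

Let $m_i(Y)=\int\xi_Y^i\,d\pi$ and $m(Y)=\int\xi_Y^Z\,d\pi$. By \eqref{xi},
\[
0=\partial_t\Psi_Y=m(Y)-\tau\nu_1m_1(Y)-\tau\nu_2m_2(Y)=(1-\tau)\,m(Y)\ .
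\]
So $m=0$ if $\tau<1$. For $\tau=1$ this is an assumption.

Now sum the second derivatives over the basis $(Y_\ell)$. By Lemma \ref{harm}, the second derivatives of the three Jacobians disappear, and there remains
\[
\sum_\ell\partial_t^2\Psi_{Y_\ell}=\sum_\ell\Big(-m(Y_\ell)^2+\frac{m_1(Y_\ell)^2}{q_1}+\frac{m_2(Y_\ell)^2}{q_2}\Big)\ .
\]
The right side is nonnegative since $m=0$, while each term on the left is nonpositive. Hence $m_1=m_2=0$, and $\partial_t^2\Psi_{Y_\ell}=0$ for each $\ell$.

The Hessian of $\Psi_{Y_\ell}$ is negative semi-definite and has a zero diagonal entry. Its off-diagonal entry must therefore vanish. With $Y=Y_\ell$, this reads
\[
0=\int\phi\,(\xi_Y^Z-\xi_Y^2)\,d\pi=\Lambda^{-1}\int_{X_2}\phi\,h\,\big(\nu_1R(\xi_Y^1f)-(1-\nu_2)\,\xi_Y^2\,Rf\big)\,dx_2\ .
\]
As $\phi$ is arbitrary, \eqref{iso} holds almost everywhere on $\{h>0\}$. On $\{h=0\}$ both sides of \eqref{iso} vanish, because $Rf=0$ there by \eqref{el} and $|R(\xi^1_Yf)|\leq C\,Rf$. By Lemma \ref{rigid}, $Rf$ is constant. Then \eqref{el} shows that $h$ is constant, and next that $f$ is constant.
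\end{proof}

\section{The sharp inequality and the extremal functions}

\begin{theorem}\label{general}
Let $(X_1,X_2,Z)$ be a Radon pair. Assume that $R$ is bounded from $L^{1/\nu_1}$ to $L^{1/(1-\nu_2)}$ and compact from $L^2$ to $L^2$. Then
\begin{equation}\label{sharp}
\|Rf\|_{1/(1-\nu_2)}\leq\|f\|_{1/\nu_1}\ ,
\end{equation}
with equality if and only if $f=C\,\omega_1(g,\cdot)^{\nu_1}$ for some $C\in\mathbb C$ and $g\in G$.
\end{theorem}

\begin{proof}
Represent a pair of exponents by the point $(1/q_1,1/q_2)$. The form $B$ is bounded at $(0,0)$, $(1,0)$, $(0,1)$ and $(\nu_1,\nu_2)$. By the Riesz--Thorin theorem it is bounded on the quadrilateral with these vertices.

Let $0<\tau<1$ and $q_i=1/(\tau\nu_i)$. The corresponding point is interior to the quadrilateral. So it lies on a segment from $(\frac12,\frac12)$ to another point of the quadrilateral, and differs from that endpoint. The operators $R-A_NR$ are uniformly bounded at that endpoint, and they tend to $0$ in norm on $L^2$ because $R$ is compact. By interpolation they tend to $0$ in norm from $L^{q_1}$ to $L^{q_2'}$. Hence $R$ is compact between these reflexive spaces, and $B$ attains its norm on $L^{q_1}\times L^{q_2}$. Taking absolute values, it does so at nonnegative functions. By Proposition \ref{max} they are constant, so the norm is $1$.

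For bounded $f$ and $h$, let $\tau\to1$. This gives
\begin{equation}\label{bil}
|B(f,h)|\leq\|f\|_{1/\nu_1}\|h\|_{1/\nu_2}\ ,
\end{equation}
and \eqref{sharp} follows by density and duality.

By \eqref{cov}, the functions $C\omega_1(g,\cdot)^{\nu_1}$ give equality. Conversely, let $f\geq0$ be extremal and of norm $1$. Choose $h\geq0$ of norm $1$ with $B(f,h)=1$, and let $d\pi=fh\,dz$. For $g\in G$, the functions $\omega_1(g^{-1},\cdot)^{\nu_1}f\circ g^{-1}$ and $\omega_2(g^{-1},\cdot)^{\nu_2}h\circ g^{-1}$ form another extremal pair, whose measure is $g_*\pi$. By Lemma \ref{centre} we may choose $g$ so that this measure is centred. By Proposition \ref{max} with $\tau=1$, the new pair is $(1,1)$. Thus $f=\omega_1(g,\cdot)^{\nu_1}$.

Finally, let $f\neq0$ be a complex-valued extremal function. Then $|f|$ is extremal, hence positive, and $|Rf|=R|f|$ almost everywhere. So the phase of $f(x_1)$ equals the phase of $Rf(x_2)$ almost everywhere on $Z$. The two sets where these phases lie in a given arc have the same measure $v$, and $B$ takes the value $v$ on their indicator functions. By \eqref{bil}, $v\leq v^{\nu_1+\nu_2}$, so $v$ is $0$ or $1$. The phase is therefore constant.
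\end{proof}

Theorem \ref{main1} now follows from Proposition \ref{bound2} and \eqref{jacgr}. Theorem \ref{main2} follows from Propositions \ref{pair} and \ref{bound1}.

\section{Other exponents, flags and affine planes}

\begin{proposition}
Let $1\leq s,t\leq\infty$. The operator $R_{j,k}$ is bounded from $L^s$ to $L^t$ if and only if
\[
\frac js\leq\frac kt\qquad\text{and}\qquad(n-k)\Big(1-\frac1t\Big)\leq(n-j)\Big(1-\frac1s\Big)\ .
\]
Its norm is then $1$.
\end{proposition}

\begin{proof}
The conditions say that $(\frac1s,1-\frac1t)$ lies in the quadrilateral of Section 7. The norm is $1$ at its four vertices, hence everywhere on it.

Conversely, let $U$ be a ball of radius $\epsilon$ in $Gr_k$, and let $U'$ be the set of $F$ contained in some $E\in U$. With $d=\dim_{\mathbb R}\mathbb F$, the measure of $U$ is of order $\epsilon^{dk(n-k)}$, and that of $U'$ is $O(\epsilon^{dj(n-k)})$. Since $R_{j,k}1_{U'}\geq1_U$, boundedness implies the first condition. The second follows by taking adjoints and orthogonal complements.
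\end{proof}

\begin{proposition}
Let $0=i_0<i_1<\dots<i_l<i_{l+1}=n$, and let $f_m\geq0$ be measurable on $Gr_{i_m}$ for $1\leq m\leq l$. For the invariant probability measure on the flags $F_1\subset\dots\subset F_l$ with $\dim F_m=i_m$,
\[
\int\prod_{m=1}^lf_m(F_m)\leq\prod_{m=1}^l\|f_m\|_{n/(i_{m+1}-i_{m-1})}\ .
\]
\end{proposition}

\begin{proof}
Put $h_1=f_1$ and $h_{m+1}=f_{m+1}\,R_{i_m,i_{m+1}}h_m$. The left side is $\|h_l\|_1$. By H\"older's inequality and Theorem \ref{main1},
\[
\|h_{m+1}\|_{n/i_{m+2}}\leq\|f_{m+1}\|_{n/(i_{m+2}-i_m)}\,\|h_m\|_{n/i_{m+1}}\ ,
\]
and the result follows by induction.
\end{proof}

Lastly, let $0\leq j<k<n$. Give the affine $j$-planes $\zeta$ of $\mathbb R^n$ the measure $d\zeta$ formed from the invariant probability measure on their directions and Lebesgue measure on the orthogonal complement. Do the same for the $k$-planes $\eta$, and for the $j$-planes inside a given $\eta$. Let $\mathcal R\varphi(\eta)=\int_{\zeta\subset\eta}\varphi(\zeta)\,d_\eta\zeta$. Let $s_m$ be the area of the unit sphere $S^m$, and put $\langle\zeta\rangle=(1+\operatorname{dist}(0,\zeta)^2)^{1/2}$.

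\begin{proposition}
The norm of $\mathcal R$ from $L^{(n+1)/(k+1)}$ to $L^{(n+1)/(j+1)}$ is
\[
\big(s_j^{\,k-n}\,s_k^{\,n-j}\,s_n^{\,j-k}\big)^{1/(n+1)}\ ,
\]
and it is attained at $\varphi(\zeta)=\langle\zeta\rangle^{-(k+1)}$.
\end{proposition}

\begin{proof}
Associate with $\zeta$ and $\eta$ the linear spans $F$ and $E$ of $\zeta\times\{1\}$ and $\eta\times\{1\}$ in $\mathbb R^{n+1}$. Apply \eqref{jacgr} to the translations, as in Lemma \ref{chart}, and normalize by the total masses. This gives
\[
dF=\frac{s_j}{s_n}\langle\zeta\rangle^{-(n+1)}d\zeta,\qquad dE=\frac{s_k}{s_n}\langle\eta\rangle^{-(n+1)}d\eta\ ,
\]
and, for $f=\langle\zeta\rangle^{k+1}\varphi$,
\[
R_{j+1,k+1}f=\frac{s_j}{s_k}\langle\eta\rangle^{j+1}\,\mathcal R\varphi\ .
\]
It remains to apply Theorem \ref{main1} in $\mathbb R^{n+1}$.
\end{proof}

\end{document}
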